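# Bounded diffeomorphism groups and the volume-preserving fragmentation norm

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the identity components of the volume-preserving diffeomorphism groups of the $n$-sphere and the $n$-ball are uniformly perfect and bounded for all $n\ge3$. This answers a question of Burago, Ivanov and Polterovich. We also prove that the identity component of the diffeomorphism group of every closed 4-manifold is uniformly perfect and bounded. Finally, on interiors of compact manifolds of dimension at least three and finite volume, we determine the volume-preserving fragmentation norm up to quasi-isometry and show that all quasimorphisms come from the fundamental group.

## 1. Introduction

Everything is $C^\infty$. A manifold $M$ is *tame* if it is connected and is the interior of a compact manifold $\bar M$, whose boundary may be empty. A *disc* is an embedded closed ball of top dimension, and a *ball* in $M$ is the interior of a disc.

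Let $\mathcal D(M)$ be the group of time-one maps of compactly supported isotopies. A *ball element* is an element of $\mathcal D(B)$ for some ball $B\subset M$. For a volume form $\mu$, let $G(M,\mu)\subset\mathcal D(M)$ be its stabilizer and $G'(M,\mu)$ the commutator subgroup of that stabilizer. The *fragmentation norm* $\|f\|_\mu$ is the least number of $\mu$-preserving ball elements with product $f$. In dimension at least three it is finite exactly on $G'(M,\mu)$.

A group is *bounded* if all its conjugation-invariant norms are bounded. It is *uniformly perfect* if every element is a product of a bounded number of commutators. Quasimorphisms are always homogeneous, and are *essential* if they are not homomorphisms.

### Previous results

By Burago–Ivanov–Polterovich [BIP], Tsuboi [Ts1, Ts2] and Fukui–Rybicki–Yagasaki [FRY], $\mathcal D(M)$ is bounded and uniformly perfect for tame $M$ of dimension $n\ne2,4$. This fails for closed orientable surfaces of positive genus [BHW]. In dimension four those results cover manifolds with a handle decomposition without 2-handles.

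For volume-preserving groups the known results are lower bounds. Gambaudo and Ghys [GG] found infinitely many independent quasimorphisms for every compact oriented surface. Polterovich [Po] transferred quasimorphisms from $\pi_1M$. Brandenbursky and Kędra [BK] showed that an essential quasimorphism on $\pi_1M$ makes the fragmentation norm stably unbounded, also for open manifolds. They assume *trivial evaluation*: the map $\pi_1\mathcal D(M)\to\pi_1M$ is trivial. This holds if $M$ is not closed or $\pi_1M$ has trivial center.

In [BIP, §1.3.2] it is asked whether $G(M,\mu)$ has an unbounded norm when $M$ is $S^n$ or a ball of finite volume, $n\geq3$. To my knowledge this question and the general four-dimensional case above have remained open.

### New results

From now on $n\ge3$.

**Theorem A.** *If $M$ is $S^n$ or an open $n$-ball of finite volume, then $G(M,\mu)$ is bounded. Every element is a product of at most $41$ commutators for the ball, and at most $82$ for the sphere.*

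**Theorem B.** *If $M$ is tame, every element of $\mathcal D(M)$ is a product of at most $k_n=56n+8$ ball elements, and of at most $24$ commutators. In particular $\mathcal D(M)$ is bounded for every closed connected 4-manifold.*

Now let $M$ be tame with $\mu(M)=1$. Choose paths from a base point to all $x\in M$, measurably in $x$ and of bounded length in $\bar M$. For an isotopy $\tilde f$ from $1$ to $f\in G(M,\mu)$, these paths close the trajectory of $x$ to a class $[\tilde f]_x\in\pi_1M$. For a quasimorphism $\psi$ on $\pi_1M$, Polterovich's quasimorphism is
$$\Psi_\mu(\tilde f)=\lim_{j\to\infty}\frac1j\int_M\psi([\tilde f^j]_x)\,\mu .$$
Let $s(\tilde f)$ be the supremum of $|\Psi_\mu(\tilde f)|$ over all $\psi$ of defect $\operatorname{def}\psi\le1$, and put $s(f)=\inf_{\tilde f}s(\tilde f)$. With trivial evaluation, the choice of $\tilde f$ does not matter.

**Theorem C.** *There is a constant $C_n$, depending only on $n$, such that for every such $(M,\mu)$ and every $f\in G'(M,\mu)$,*
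$$\tfrac14\,s(f)\le\|f\|_\mu\le C_n\,(1+s(f)).$$

**Corollary D.** *Let $M$ be tame and of finite volume.*

1. *If $\pi_1M$ has no essential quasimorphism, for example if it is amenable, then $G'(M,\mu)$ is bounded and uniformly perfect.*
2. *If $M$ has trivial evaluation, then $\psi\mapsto\Psi_\mu$ is an isomorphism from the quasimorphisms of $\pi_1M$, modulo homomorphisms, onto the space of all quasimorphisms of $G'(M,\mu)$.*

Allowing only balls of volume below a fixed bound, as in [BK], changes $\|\cdot\|_\mu$ by a bounded factor (Lemma 5.6). So for these manifolds the sufficient condition of Brandenbursky and Kędra is also necessary.

## 2. Standard tools

Write ${}^ux=uxu^{-1}$ and $[x,y]=xyx^{-1}y^{-1}$. A *multidisc* is a finite disjoint union of discs. In a connected manifold every multidisc lies in a ball. The *track* of a disc under an isotopy is the path traced in the oriented frame bundle by a frame at its center. Below, $U$ is a connected manifold.

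**(F1) Moser's theorem** [Mo]. If $\nu-\nu'$ has compact support and integral zero, then $h_*\nu=\nu'$ for some $h\in\mathcal D(U)$. For differences supported in a fixed compact set, $h$ can be chosen continuously, with support in a fixed compact set, and with $h=1$ when $\nu=\nu'$. Also, volume forms on $U$ of the same finite total volume are diffeomorphic [GS].

**(F2) Extension.** An embedding into $U$ of a neighborhood of a multidisc $D\subset U$ that preserves $\mu$ agrees near $D$ with an element of $G(U,\mu)$. The homotopy classes of the tracks can be prescribed. This follows from isotopy extension and (F1) in the complement of the image.

**(F3) Trivial tracks.** Suppose an isotopy ends at a map equal to the identity near a multidisc $D$, and all tracks of $D$ are null-homotopic. Then it is homotopic, relative to its ends, to an isotopy compactly supported in $U\setminus D$. Indeed, restriction to a slightly larger multidisc is a fibration. Its base is equivalent to a framed configuration space, whose loops are classified by their tracks because $n\ge3$.

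In particular, an isotopy ending at $f\in G(U,\mu)$, $f\neq1$, is homotopic to the product of one supported in a ball and one supported off a point, both ending in $G(U,\mu)$. To see this, choose $p\ne f(p)$, represent its trajectory by an embedded arc, and apply (F2) in a ball around that arc. We call this *puncturing*.

**(F4) Thurston's theorems** [Ban]. The groups $\mathcal D(U)$ and $G'(U,\mu)$ are perfect. The latter is generated by $\mu$-preserving ball elements and is the kernel of flux. For noncompact $U$, flux is a surjection
$$G(U,\mu)\to H_c^{n-1}(U;\mathbb R)\cong H_1(U;\mathbb R),$$
natural under inclusions. In particular $G(B,\mu)$ is perfect for a ball $B$.

**(F5) Displacement** [BIP, §2]. An element $F$ *$m$-displaces* a subgroup $H$ if the groups ${}^{F^j}H$, $0\le j\le m$, commute pairwise. Then, for any conjugation-invariant norm, a product of $m$ commutators of $H$ has norm at most $14\|F\|$. A single commutator has norm at most $4\|F\|$.

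We need a variant of another identity from [BIP].

**Lemma 2.1.** *Suppose $F$ $m$-displaces $H$, and $x_0,\dots,x_m\in H$. If $x_0\cdots x_m$ is a product of $m$ commutators of $H$, then $x=\prod_j{}^{F^j}x_j$ is a product of two commutators.*

*Proof.* Write $x_0\cdots x_m=c_0\cdots c_m$, where $c_0=1$ and each $c_j$ is a commutator. Put $y_{-1}=1$ and $y_j=c_j^{-1}y_{j-1}x_j$, so that $y_m=1$. With $y=\prod{}^{F^j}y_j$ and $c=\prod{}^{F^j}c_j$,
$$x=[F,y^{-1}]\cdot y^{-1}cy. \tag{1}$$
The element $c$ is a single commutator. ∎

## 3. Finger moves and Theorem B

Part (i) of the next lemma is essentially due to [BIP, Ts1]. Part (ii) uses the reordering of finger and Whitney moves familiar from four-dimensional pseudo-isotopy theory [Qu].

**Lemma 3.1.** *Let $K,L$ be transverse, properly embedded submanifolds of positive dimension in a connected manifold $U$. Let $f\in\mathcal D(U)$ with $fK$ transverse to $L$.*

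*(i) If $\dim K+\dim L<n$, then $f=wab$, where $w$ is a ball element, $a\in\mathcal D(U\setminus L)$ and $b\in\mathcal D(U\setminus K)$.*

*(ii) If $\dim K=\dim L=n/2$, then $f=w'wab$, where $w,w'$ are ball elements and $a,b$ are ends of compactly supported isotopies preserving $L,K$ respectively.*

*Proof.* Call $g\in\mathcal D(U)$ *admissible* if $gK$ is transverse to $L$. Write $g\sim g'$ if they are joined by a path of admissible maps. By isotopy extension, $g\sim g'$ implies $g'=agb$, with $a,b$ as in the statement. Ball elements are closed under conjugation. So it suffices to show that $f\sim w'wg_0$ with $g_0\sim1$, where one ball factor is absent in case (i).

*Cells.* Let $g$ be admissible. A *$g$-isotopy* is a compactly supported isotopy preserving both $gK$ and $L$. A *core* is either an arc from $gK\setminus L$ to $L\setminus gK$ or, in case (ii), a Whitney disc. Its interior is required to miss $gK\cup L$. A *cell* for $g$ is a disc $V$ containing a core in its interior, such that $g$-isotopies supported near $V$ compress $V$ into any neighborhood of the core. It is an *arc cell* if its core is an arc.

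A small $g$-isotopy moves an arc core off any finite family of cores. First move its endpoints within $gK$ and $L$, then put its interior in general position. This works because $1+1<n$, and $1+2<n$ in case (ii). By compression, two disjoint unions of cells can therefore be separated by a $g$-isotopy, provided one of them consists of arc cells.

If $\varphi$ is the end of a $g$-isotopy and $cg$ is admissible, then
$$({}^\varphi c)g\sim cg. \tag{2}$$

*Moves.* A generic isotopy $f_t$ from $1$ to $f$ is admissible except at finitely many times. At each such time there is one bad point, with one of the following standard models, up to reversing time.

In case (i), bad points occur only if $\dim K+\dim L=n-1$. The model is $L=\mathbb R^l\times0\times0$ and $K_t=0\times\mathbb R^k\times\{t\}$.

In case (ii), use coordinates $(x,y,u,v)\in\mathbb R^2\times\mathbb R^{n/2-1}\times\mathbb R^{n/2-1}$. The model is
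$$L=\{y=0,\ v=0\},\qquad K_t=\{y=x^2-t,\ u=0\}.$$

A rounded coordinate box $V$ is a cell for all small $t\ne0$. In (i) its core is the segment between the two sheets. In (ii) its core is that segment for $t<0$, and the planar Whitney disc $x^2-t\le y\le0$ for $t>0$. The compression takes place in the $(x,y)$-plane, with $u,v$ contracted linearly.

Cutting off the motion near the bad point shows that crossing a bad time changes the class of $g$ to that of $cg$. Here $c\in\mathcal D(\operatorname{int}V)$, and $V$ is a cell for both $g$ and $cg$, and an arc cell for at least one of them. This holds for every representative of the class, since for $agb$ we can use ${}^ac$ and $aV$.

*Induction.* We claim that for each admissible time $t$ there are admissible maps $g\sim f_t$ and $g_*$ such that:

- $g_*=w'g$, where $w'\in\mathcal D(\operatorname{int}W')$ and $W'$ is a disjoint union of arc cells for $g$;
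- $wg_*\sim1$, where $w\in\mathcal D(\operatorname{int}W)$ and $W$ is a disjoint union of cells for $g_*$.

Initially $W$ and $W'$ are empty. Let $(c,V)$ be the next move. By separation and (2), we may assume $V\cap W'=\emptyset$.

If $V$ is an arc cell for $cg$, replace $(g,W',w')$ by $(cg,\ W'\cup V,\ w'c^{-1})$ and keep the other data. In case (i) this always applies, so $W$ stays empty.

Otherwise $V$ is an arc cell for $g$, and hence for $g_*$. Perturb and compress $V$ away from $W'$, and compress $W$ by a $g_*$-isotopy, until $V\cap W=\emptyset$. Conjugate $c$ and $w$ accordingly, using (2). Since $c$ commutes with $w'$, we may replace $(g,g_*,W,w)$ by $(cg,\ cg_*,\ W\cup V,\ wc^{-1})$.

At the end, $f\sim w'^{-1}w^{-1}(wg_*)$. Since $W$ and $W'$ are multidiscs, the lemma follows. ∎

**Proof of Theorem B.** Call an element of $\mathcal D(M)$ *cylindrical* if it belongs to $\mathcal D(O)$ for an open set $O\cong Y\times\mathbb R$ with $Y$ closed.

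A cylindrical element is a product of $14n$ ball elements, and also of two commutators. Indeed, by (F4) it is a product of some number $j$ of commutators supported in a slab. Cover $Y$ by the interiors of $n$ multidiscs, and let $F$ be a product of $n$ compactly supported upward pushes over them, moving every point of $Y\times0$. The images of $Y\times0$ under powers of $F$ are disjoint. After dilating $\mathbb R$, the first $j+1$ images of the slab are disjoint. Now use (F5) and Lemma 2.1. Likewise every ball element is a product of two commutators in its ball.

Put $m=\lfloor n/2\rfloor$. Choose a proper self-indexing Morse function $M\to[0,\infty)$ with finitely many critical points, and a complete gradient-like field. Let $\Theta$ be the closed union of the ascending and descending manifolds of dimension less than $m$.

The trace of $\Theta$ under an isotopy has dimension at most $m$, and $m+(m-1)<n$. Within the support of the isotopy, the trace therefore misses a generic isotopic copy $\Theta'$. Cutting off the generating field writes any element of $\mathcal D(M)$ as a product of an element of $\mathcal D(M\setminus\Theta')$ and one of $\mathcal D(M\setminus\Theta)$.

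So let $f\in\mathcal D(U)$, where $U=M\setminus\Theta$. Let $K_-$ and $K_+$ be the unions of the descending and of the ascending manifolds of dimension $m$. Each is a finite disjoint union of properly embedded copies of $\mathbb R^m$ in $U$.

If $n$ is odd, put $K=K_-\cup K_+$. The gradient flow identifies $U\setminus K$ with a regular level times $\mathbb R$. Let $L$ be a parallel copy of $K$ missing $K\cup fK$. By Lemma 3.1(i), $f$ is a product of one ball element and two cylindrical elements.

If $n$ is even, both $U\setminus K_-$ and $U\setminus K_+$ are such products. Apply Lemma 3.1(ii) to $K=K_-$ and a generic small perturbation $L$ of $K_+$. Cut off the isotopy of $a$ to a tubular neighborhood of $L$, which is a disjoint union of copies of $\mathbb R^n$. This writes $a$ as a ball element times an element of $\mathcal D(U\setminus L)$. Treat $b$ in the same way. Then $f$ is a product of four ball elements and two cylindrical elements.

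The bounds $2(4+28n)$ and $24$ follow. Finally, every ball element is conjugate into one fixed displaceable ball. By (F5), every norm is bounded on ball elements, and hence on $\mathcal D(M)$. ∎

## 4. Joining holes to the boundary

Let $M$ be tame and not closed, and let $D\subset M$ be a multidisc. A *drain* $K$ is a disjoint union of neat arcs in $\bar M\setminus\operatorname{int}D$, one from each component of $D$ to $\partial\bar M$. The manifold $M_K=M\setminus(D\cup K)$ is diffeomorphic to $M$, and its inclusion in $M$ is a homotopy equivalence.

**Lemma 4.1.** *Every $f\in G(M\setminus D,\mu)$ is a product of three elements $f_i\in G(M_{K_i},\mu)$, for three disjoint drains $K_i$.*

*Proof.* Put $U=M\setminus D$. Choose a drain $K_1$, and then a drain $K_2$ missing $K_1\cup fK_1$. Apply Lemma 3.1(i), and choose a third drain $K_3$ missing $K_1$, $K_2$ and the resulting ball. We get $f=h_3h_2h_1$ with $h_i\in\mathcal D(M_{K_i})$.

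Take indices modulo $3$. Put $\nu_0=\mu$ and $\nu_i=(h_i)_*\nu_{i-1}$, so that $\nu_i=\nu_{i-1}$ near $K_i$. Choose a volume form $\nu$ on $U$ which equals $\nu_i$ near $K_i$, with $\nu-\mu$ compactly supported and of integral zero. By (F1) there are
$$k_i\in\mathcal D\bigl(U\setminus(K_i\cup K_{i+1})\bigr),\qquad (k_i)_*\nu_i=\nu .$$
The maps $k_ih_ik_{i-1}^{-1}$ lie in $G(M_{K_i},\nu)$, and their product is $k_0fk_0^{-1}$. Conjugate by $k_0^{-1}$. ∎

## 5. Proof of Theorem A

By (F1), we may take the ball to be $Q=(0,1)^n$ with Lebesgue measure $\mu$. Put $G=G(Q,\mu)$.

By (F4), each $f\in G$ is a product of some number of commutators. We show that changing their entries on a set of sufficiently small measure costs only five commutators. This lets us pass to piecewise affine entries, and then to a wreath product built from $SL_n(\mathbb Q)$.

### 5.1. Commutators of small support

Let $S\to SL_n(\mathbb R)$ be the universal cover, which has degree two. Let $\mathcal F$ be the group of diffeomorphisms $a$ of Jacobian one between open subsets of full measure in $Q$, each equipped with a continuous lift $\tilde da$ of its derivative to $S$. Two elements are identified if they agree on an open set of full measure. Composition uses the chain rule. Put
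$$|a|=1-\mu\bigl(\operatorname{int}\{x:a(x)=x,\ \tilde da(x)=1\}\bigr).$$
Then $\operatorname{dist}(a,b)=|a^{-1}b|$ is a bi-invariant metric.

We embed $G$ in $\mathcal F$ using the lift equal to $1$ near $\partial Q$. This lift records the homotopy classes of tracks. Every open set is filled by a multidisc up to arbitrarily small measure, so $G$ is dense in $\mathcal F$ by (F2).

**Lemma 5.1.** *If $g\in G$ and $|g|<\varepsilon$, then $g$ is a product of three elements of groups $G(B,\mu)$ with $\mu(B)<\varepsilon$.*

*Proof.* By (F3), $g\in G(Q\setminus D,\mu)$ for a multidisc $D$ of volume greater than $1-\varepsilon$. Apply Lemma 4.1. ∎

**Lemma 5.2.** *Put $\varepsilon_N=1/(27N(3N+1))$. If $g_i,h_i\in G$ and $|g_i|<\varepsilon_N$, then $r=\prod_{i=1}^N[g_i,h_i]$ is a product of five commutators.*

*Proof.* Write $\varepsilon=\varepsilon_N$. By Lemma 5.1 and the identity $[xy,h]={}^x[y,h]\,[x,h]$, the element $r$ is a product of $3N$ commutators $[g,h]$ with $g\in G(B,\mu)$ and $\mu(B)<\varepsilon$.

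For fixed $g$, such a commutator depends only on $h|_B$. Apply (F2) to $\bar B$ together with a large multidisc outside $\bar B\cup h\bar B$. This lets us assume $|h|<2\varepsilon$. Factor each $h$ by Lemma 5.1. Also, since $|r|<2N\varepsilon$, write $r=r_1r_2r_3$ using balls of volume less than $2N\varepsilon$.

Let $V$ be the union of all the balls used. Then $\mu(\bar V)<27N\varepsilon$. Choose a volume form $\nu$ on $Q$, equal to $\mu$ near $\bar V$, with total volume less than $27N\varepsilon$. By (F1), there is an isomorphism $\iota$ from $(Q,\nu)$ onto a ball $(W,\mu)$ whose closure lies in the slab $0<x_1<1/(3N+1)$.

The copy $r'=\iota r\iota^{-1}$ is a product of $3N$ commutators in $G(W,\mu)$. By (F2), some element of $G$ $3N$-displaces that group, by translating $W$ through successive slabs. So $r'$ is a product of two commutators by Lemma 2.1.

The map $\iota$ preserves $\mu$ near the disc supporting $r_j$. By (F2), $\iota r_j\iota^{-1}$ is therefore conjugate to $r_j$ in $G$. Hence $rr'^{-1}$ is a product of three commutators. ∎

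### 5.2. A central extension

Let $\mathcal S\subset G^{\mathbb N}$ be the normal subgroup of sequences with $|g_j|\to0$. Then
$$E=G^{\mathbb N}/[\mathcal S,G^{\mathbb N}]\longrightarrow G^{\mathbb N}/\mathcal S$$
is a central extension. By density, $\mathcal F$ embeds in $G^{\mathbb N}/\mathcal S$. Let $\ell$ be commutator length in $E$, and map $G$ to $E$ by constant sequences.

An element of $[\mathcal S,G^{\mathbb N}]$ is a finite product of commutators whose first entries lie in $\mathcal S$. Applying Lemma 5.2 to a late term of the sequences gives
$$\operatorname{cl}_G(f)\le\ell(f)+5\qquad(f\in G). \tag{3}$$

For $a,b\in\mathcal F$, let $\{a,b\}\in E$ be the commutator of any lifts. For $\mathbf a\in\mathcal F^{2N}$, put $w(\mathbf a)=\prod_{i=1}^N\{a_{2i-1},a_{2i}\}$. Then
$$\max_i\operatorname{dist}(a_i,b_i)<\varepsilon_{2N}\quad\Longrightarrow\quad \ell\bigl(w(\mathbf a)w(\mathbf b)^{-1}\bigr)\le5. \tag{4}$$
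To see this, change one entry at a time, using $[xb,y]=[x,{}^by][b,y]$ and its inverse. The quotient becomes a product of $2N$ brackets $\{x,h\}$ with $|x|<\varepsilon_{2N}$. Apply Lemma 5.2 termwise to representing sequences.

For $\mathbf{ae}=(a_ie_i)_i$ and any lifts $\tilde e_i\in E$, expanding the word gives
$$w(\mathbf{ae})=\Bigl(\prod_{j=1}^{4N}{}^{u_j}\tilde e_{i(j)}^{\,\pm1}\Bigr)\,w(\mathbf a). \tag{5}$$
Here the $u_j$ are initial subwords of $\prod[a_{2i-1},a_{2i}]$. We call them the *prefixes* of $\mathbf a$. They do not depend on $\mathbf e$.

For a subgroup $H\le\mathcal F$, let $H^*\le E$ be generated by the brackets of elements of $H$. If $H$ is perfect, every element of $H$ has a lift in $H^*$.

### 5.3. Piecewise affine maps

Let $\Lambda\subset S$ be the preimage of $SL_n(\mathbb Q)$.

**Lemma 5.3.** *Let $k\ge8$. In any central extension of $\mathrm{Alt}(k)$, each element of the commutator subgroup is a product of two commutators. For $\Lambda^k\rtimes\mathrm{Alt}(k)$ the same holds with five.*

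*Proof.* The commutator subgroup of a central extension of a perfect group is a quotient of the universal central extension.

Every element of $\mathrm{Alt}(k)$ is a commutator [Or]. Its Schur multiplier has order two and is generated by the commutator of lifts of $(12)(34)$ and $(13)(24)$. This proves the first assertion.

The group $\Lambda$ is perfect, because the kernel of $\Lambda\to SL_n(\mathbb Q)$ is generated by the commutator of lifts of $\operatorname{diag}(-1,-1,1,\dots,1)$ and $\operatorname{diag}(-1,1,-1,1,\dots,1)$. Its universal central extension is thus that of $SL_n(\mathbb Q)$. This is the Steinberg group, with kernel $K_2(\mathbb Q)$ over $SL_n(\mathbb Q)$ [St, §7].

Every element of $SL_n(\mathbb Q)$ is a product of at most two commutators [Th]. Every element of $K_2(\mathbb Q)$ is a single Steinberg symbol [Le], and so is a commutator of lifts of diagonal matrices. Hence three commutators suffice for $\Lambda$.

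In a central extension of $\Lambda^k\rtimes\mathrm{Alt}(k)$, let $X_1,\dots,X_k,X$ be the commutator subgroups of the preimages of the factors. The $X_i$ are perfect and commute modulo the center, so they commute. The group $X$ permutes them. The subgroup $X_1\cdots X_kX$ maps onto the quotient, so it contains all commutators. Each of its elements is a product of $3+2$ commutators. ∎

A *grid* is a subdivision of $Q$ into equal cubes. Define the following subgroups of $\mathcal F$.

- $\mathcal A$ consists of the maps that are locally affine with rational coefficients.
- $\mathcal T\subset\mathcal A$ consists of those with $\tilde da=1$.
- $\Sigma\subset\mathcal T$ consists of the even permutations, by translations, of the cubes of some grid.
- For a fixed grid with $k\geq8$ cubes, $\mathcal W\subset\mathcal A$ consists of the maps that permute its cubes evenly, up to null sets, with $\tilde da$ constant on each cube.

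Write $\mathcal T(q)$ and $\Sigma(q)$ for the rescaled copies on a grid cube $q$. The group $\Sigma$ is a directed union of alternating groups, so it is perfect. It is dense in $\mathcal T$: restrict an element to finitely many rational cubes of nearly full measure, pass to a common denominator, and extend to an even permutation.

We use the following observation repeatedly.

$(*)$ *Two bounded open sets of equal volume have open subsets of full measure related by a bijection that is locally a rational translation.*

To construct it, match equal numbers of small congruent rational cubes filling at least half of each set, remove their closures, and repeat.

By $(*)$, the image of a cube under any matrix of $SL_n(\mathbb Q)$ can be translated piecewise back onto the cube. Hence $\mathcal W\to\Lambda^k\rtimes\mathrm{Alt}(k)$ is onto. Its kernel is $\mathcal K=\prod_q\mathcal T(q)$.

**Lemma 5.4.** *We have $\ell\le7$ on $\mathcal T^*$, $\ell\le17$ on $\mathcal W^*$, and $\ell\le29$ on $\mathcal A^*$.*

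*Proof.* For $\mathcal T^*$, approximate all entries of a word by elements of one alternating group. Then (4) and Lemma 5.3 give $5+2$.

For $\mathcal W^*$, let tildes denote preimages in $E$. The group $\tilde{\mathcal W}/[\tilde{\mathcal K},\tilde{\mathcal W}]$ is a central extension of $\Lambda^k\rtimes\mathrm{Alt}(k)$. So an element of $\mathcal W^*$ is a product of five commutators and a word $\prod\{t_j,x_j\}$, with $t_j\in\mathcal K$ and $x_j\in\mathcal W$.

At a cost of five more commutators, (4) lets us take the $t_j$ in the perfect group $\prod_q\Sigma(q)$. They then have lifts in $\mathcal K^*$, which is normalized by $\tilde{\mathcal W}$. So the word lies in $\mathcal K^*\subset\mathcal T^*$. The total is $5+5+7$.

Now let $\mathbf b\in\mathcal A^{2N}$ and put $\eta=\varepsilon_{2N}/2$. Choose a family $\mathcal P$ of cubes of one grid, of total volume greater than $1-\eta$, on each of which all the $b_i$ and all prefixes of $\mathbf b$ are defined and affine. The group $\Sigma_{\mathcal P}=\prod_{p\in\mathcal P}\Sigma(p)$ is perfect, and ${}^u\Sigma_{\mathcal P}\subset\mathcal T$ for each prefix $u$. Using lifts in $\Sigma_{\mathcal P}^*$ in (5), we obtain
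$$w(\mathbf b\boldsymbol\sigma)w(\mathbf b)^{-1}\in\mathcal T^*\qquad\text{for all }\boldsymbol\sigma\in\Sigma_{\mathcal P}^{2N}. \tag{6}$$

Refine the grid so that, for each $i$, the fine cubes contained in the parallelepipeds $b_i(p)$, $p\in\mathcal P$, have total volume greater than $1-\eta$. In each $p$ select as many fine cubes as there are in $b_i(p)$. Take $c_i$ in the group $\mathcal W$ of the fine grid, sending the selected cubes of $p$ to those in $b_i(p)$, with lifted derivative $\tilde db_i|_p$ on them.

On the selected cubes of $p$, the map $b_i^{-1}c_i$ takes values in $p$ and has lifted derivative $1$. By $(*)$, this restriction extends to an element of $\mathcal T(p)$. By density there is $\sigma_i\in\Sigma_{\mathcal P}$ with $\operatorname{dist}(b_i\sigma_i,c_i)<2\eta$. Then (6) and (4) give $\ell(w(\mathbf b))\le7+5+17$. ∎

### 5.4. Smooth maps

For a closed cube $C\subset Q$ concentric with $Q$, let $G_C$ consist of the elements of $G$ that are the identity outside $C$. It is Polish in the $C^\infty$ topology, being an open subgroup of the group of all volume-preserving diffeomorphisms supported in $C$.

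**Lemma 5.5.** *There are an integer $m$, a concentric closed cube $C\subset C'\subset Q$, and a neighborhood of $1$ in $G_C$ whose elements are products of $m$ commutators of $G_{C'}$.*

*Proof.* Exhaust $Q$ by concentric cubes $C_j\supset C$. Let $A_j\subset G_C$ consist of the products of $j$ commutators of $G_{C_j}$. These analytic sets cover $G_C$ by (F4), so one of them is nonmeager. By Pettis's theorem, $A_j^{-1}A_j$ is then a neighborhood of $1$ [Ke, 9.9 and 21.6]. ∎

**The commutator bound.** Let $f\in G$. By (F4), $f=\prod_{i=1}^N[a_{2i-1},a_{2i}]$ with $a_i\in G$. Choose $\eta>0$ with $(8N+1)\eta<\varepsilon_{2N}$. Let $C^-\subset C$ be the concentric closed cubes of volumes $1-2\eta$ and $1-\eta$. Write $C_q^-\subset C_q$ for their copies in a grid cube $q$. Take $m$ and $C'$ from Lemma 5.5.

Consider a coarse grid of mesh $\delta$, with the number of cubes divisible by $m+1$, and its subdivision of mesh $\delta/R$. Call a fine cube $p$ *good* if each prefix $u$ of $\mathbf a$ maps $p$ into some $C_q$, with $q$ coarse.

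Fix $R$ so large that $u(p)\subset C_q$ whenever $u(p)$ meets $C_q^-$. This choice depends only on $\eta$ and the Lipschitz constants of the prefixes, and not on $\delta$. The good cubes then have total volume at least $1-8N\eta$. We now let $\delta\to0$.

For each good cube $p$, with center $x$, choose a rational affine map $\alpha_{i,p}$ of determinant one such that
$$\alpha_{i,p}(x)=a_i(x)+O(\delta^2),\qquad d\alpha_{i,p}=da_i(x)+O(\delta).$$
Extend $a_i$ by the identity to $\mathbb R^n$. After $p$ is rescaled to unit size, $a_i^{-1}\alpha_{i,p}$ tends to the identity in $C^\infty$, uniformly in $p$.

Cut this map off outside $C_p$, and correct the volume by (F1) in the connected shell $\operatorname{int}p\setminus C_p$. We obtain $e_{i,p}\in G(\operatorname{int}p,\mu)$ with $a_ie_{i,p}=\alpha_{i,p}$ on $C_p$. The rescaled maps $e_{i,p}$ still tend uniformly to $1$ in $C^\infty$. Put $e_i=\prod_pe_{i,p}$.

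By $(*)$, the restriction of $a_ie_i$ to the good cubes $C_p$ extends to some $b_i\in\mathcal A$. Then $\operatorname{dist}(a_ie_i,b_i)<\varepsilon_{2N}$. By (4) and Lemma 5.4,
$$\ell(w(\mathbf{ae}))\le34 .$$

By (5), $w(\mathbf{ae})=rf$, where $r\in G$ is a product of $4N$ maps ${}^ue_i^{\pm1}$. By goodness, $r$ is a product over the coarse cubes $q$ of rescaled copies of elements $r_q\in G_C$. At scale $\delta$, the prefixes and their inverses have uniformly bounded derivatives of each positive order. So $r_q\to1$ in $C^\infty$, uniformly in $q$.

For small $\delta$, any product of $m+1$ of the $r_q$ therefore lies in the neighborhood of Lemma 5.5. Divide the coarse cubes into ordered blocks of $m+1$. By (F2), a single $F\in G$ translates each $C'_q$ to the next one in its block. Lemma 2.1, applied to all blocks at once, shows that $r$ is a product of two commutators.

Thus $\ell(f)\le36$, and (3) gives $\operatorname{cl}_G(f)\le41$. By puncturing, an element of $G(S^n,\mu)$ is a product of two volume-preserving ball elements, and hence of $82$ commutators.

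**Boundedness.** This follows from the next lemma, whose first part adapts an idea of Fathi [Fa].

**Lemma 5.6.** *For each $\theta>0$, every element of $G$ is a product of boundedly many elements of groups $G(B,\mu)$ with $\mu(B)<\theta$. For connected $M$ of finite volume, every conjugation-invariant norm on $G'(M,\mu)$ is bounded on volume-preserving ball elements.*

*Proof.* Given $f\in G$, choose a disc $D$ of volume $1/3$, and a multidisc $D'$ of volume greater than $1/4$ missing $D\cup fD$. By (F2), some $g\in G$ agrees with $f$ near $D$ and with $1$ near $D'$, lifts included. Then $|g|<3/4$ and $|g^{-1}f|<3/4$. Lemma 5.1 writes $f$ using six balls of volume less than $3/4$. Iterating proves the first assertion.

For the second, fix a ball $W$ displaced by some $F\in G'(M,\mu)$. A ball element is a bounded product of elements supported in balls of volume less than $\mu(W)$. By (F1) and (F2), each of these is conjugate into $G(W,\mu)$. The conjugator can be taken in $G'(M,\mu)$ by correcting its flux outside the ball. Each such factor has norm at most $41\cdot4\|F\|$ by (F5). ∎

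This completes the proof of Theorem A.

## 6. Proof of Theorem C

We use the standard properties of $\Psi_\nu$ for forms $\nu$ of total volume one [Po, BK]. It is a homogeneous quasimorphism on isotopy classes, of defect at most $4\operatorname{def}\psi$. It vanishes on isotopies supported in balls. It is independent of the auxiliary paths, so it is unchanged when an element of $\mathcal D(M)$ transports both the isotopy and the form. These properties give the lower bound.

By puncturing, it suffices to prove the upper bound for $M$ not closed and $f\in G(M,\mu)$ with $s(f)<\infty$. In this case tracks do not depend on the isotopy. Put $\kappa=(n+1)k_n$.

Fix a handle decomposition, with one 0-handle, of a slightly shrunken copy of $\bar M$ inside $M$. A *standard handlebody* is an image under $\mathcal D(M)$ of the interior of the union of the 0- and 1-handles. By general position, every finite graph lies in a standard handlebody.

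### 6.1. Concentrating the volume

A family of *marked discs* consists of disjoint discs $D_j$ with $\mu$-preserving parametrizations by one small round disc. They carry copies $b_j$ of one nonnegative $n$-form of integral one, supported in the interior. A map *permutes* marked discs if it does so respecting the parametrizations near them.

**Proposition 6.1.** *Let $f\in G(M,\mu)$. There exist the complement $M_0$ of a closed collar in $\bar M$, marked discs $D_1,\dots,D_d\subset M_0$, a multidisc $D_*\subset M_0$ disjoint from them, masses $m_j>0$ with $\sum m_j\ge1/4$, and $g\in G'(M_0\setminus D_*,\mu)$ with the following properties.*

1. *The map $g$ permutes the $D_j$, preserving masses, and belongs to $\mathcal D(H)$ for a standard handlebody $H$.*
2. *For every small $t>0$ there is $v\in\mathcal D(M)$ such that $\nu^t=v_*\mu$ equals $t\mu+\sum m_jb_j$ on $M_0\setminus D_*$, and $\|vfv^{-1}g^{-1}\|_{\nu^t}\le\kappa$.*

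*Proof.* By Theorem B, $f=h_k\cdots h_1$ with $k=k_n$ and $h_i\in\mathcal D(B_i)$. Put $\nu_i=(h_i\cdots h_1)_*\mu$, with indices modulo $k$. Choose balls $B_i\Subset B_i'\Subset B_i''$, and choose $M_0$ containing their closures, with $\mu(M_0)\ge1/2$.

Using a fine triangulation, cover $\bar M_0$ by the interiors of finitely many small discs $U_\alpha$, each meeting $M_0$. Color them with $0,\dots,n$ so that discs of the same color are disjoint. Take them so small that those meeting $\bar B_i$ lie in $B_i'$, and those meeting $\bar B_i'$ lie in $B_i''$.

The union of $B_i'$ with all discs of one color then lies in a ball. Indeed, the discs meeting $\partial B_i''$ can be shrunk off that sphere by an isotopy fixing $B_i'$ and the other discs. The union then lies in a multidisc.

Choose $\rho_\alpha\ge0$, supported in $\operatorname{int}U_\alpha$, with sum at most one and equal to one on $M_0$. Choose $0<t_0\le1/2$ with $\nu_i>t_0\mu$ for all $i$, and put
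$$m_{i\alpha}=\int\rho_\alpha(\nu_i-t_0\mu).$$
From time $i-1$ to time $i$, these masses are only redistributed among the $U_\alpha$ meeting $B_i$.

We thus have a circulation on the finite directed graph with vertices $(i,\alpha)$ and edges $(i-1,\alpha)\to(i,\alpha')$, where either $\alpha=\alpha'$ or both discs meet $B_i$. The flow through $(i,\alpha)$ is $m_{i\alpha}$. Decompose the circulation into simple cycles $\zeta$ with weights $m_\zeta>0$.

Choose distinct points $x_{\zeta\alpha},x_{*\alpha}\in M_0\cap\operatorname{int}U_\alpha$, off all the $\partial B_i'$. For each $i$, connect the points lying in $B_i'$ by a graph in $B_i'$, in general position. Choose a standard handlebody $H$ containing all these points and graphs. Take tiny marked discs in $H$ around the points, with forms $b_{\zeta\alpha}$ and $b_{*\alpha}$. Let $D_*$ be the union of the starred discs.

Say that the disc $(\zeta,\alpha)$ is *occupied at time $i$*, with mass $m_\zeta$, if $\zeta$ passes through $(i,\alpha)$. By (F2), there is $g_i\in G((H\cap B_i')\setminus D_*,\mu)$ carrying the discs occupied at time $i-1$ to their successors along the cycles. Put $g=g_k\cdots g_1$, and let the $D_j$ be the discs occupied at time zero. Their total mass is at least $(1-t_0)\mu(M_0)\ge1/4$. This proves (1).

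For $0<t\le t_0$ and $0\le c\le n+1$, define
$$\beta_{i\alpha}=\sum_{\zeta\ni(i,\alpha)}m_\zeta b_{\zeta\alpha}+(t_0-t)\Bigl(\int\rho_\alpha\mu\Bigr)b_{*\alpha},$$
$$\nu_{i,c}=\nu_i+\sum_{\operatorname{color}(\alpha)<c}\bigl(\beta_{i\alpha}-\rho_\alpha(\nu_i-t\mu)\bigr).$$
Each summand has integral zero, and $\nu_{i,c}\ge t\mu$. So we have a rectangular array of volume forms.

By (F1), choose horizontal maps $\nu_{i-1,c}\to\nu_{i,c}$ in $\mathcal D(B_i')$. We may use $h_i$ for $c=0$ and $g_i$ for $c=n+1$. Choose vertical maps $\nu_{i,c}\to\nu_{i,c+1}$ by applying (F1) in each disc of color $c$, with the same choices for $i=0$ and $i=k$.

The composite around each of the $\kappa$ squares is a ball element preserving the form at its corner. Let $v$ be the composite of the vertical maps for $i=0$. Then $vfv^{-1}g^{-1}$ is a product of $\kappa$ conjugates of these composites, each preserving $\nu^t=\nu_{0,n+1}$. ∎

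Conjugating by $v^{-1}$, we get in particular:

$(**)$ *Every element of $G(M,\mu)$ is a product of $\kappa$ volume-preserving ball elements and an element of $G(H,\mu)$, for some standard handlebody $H$.*

### 6.2. Adding volume in holes

**Proposition 6.2.** *Let $M$ be tame, not closed, and of finite volume. Let $D$ be a multidisc and $r\in G'(M\setminus D,\mu)$. Then $\|r\|_\nu\le3(\kappa+29)$ for every volume form $\nu$ that equals $\mu$ outside $D$ and has sufficiently large total volume.*

*Proof.* Write $r=r_1r_2r_3$ by Lemma 4.1. The complement of $D$ and all three drains surjects onto $H_1(M;\mathbb R)$. Inserting cancelling factors supported there, we may assume that each $r_i$ has zero flux.

Apply $(**)$ in $M_{K_i}$. Up to $\kappa$ ball elements, $r_i$ lies in $G(H,\mu)$ for a standard handlebody $H$ of $M_{K_i}$. Its flux in $H$ is a real combination of the attaching circles of the 2-handles. Slightly enlarged, these handles form a multidisc, so one more ball element, supported in $H$, cancels this flux. All these ball elements are supported off $D$, so they preserve $\nu$.

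By (F4), what remains is a product of some number $m$ of commutators of $G'(H,\mu)$, with $m$ independent of $\nu$. By (F5), it suffices to find $F$ with $\|F\|_\nu\le2$ such that $\bar H,F\bar H,\dots,F^m\bar H$ are disjoint.

The orientable handlebody $\bar H$ has a neighborhood $Y^+\times\mathbb R$ in which it lies inside $Y\times[-1,1]$. Here $Y$ is a compact $(n-1)$-dimensional 1-handlebody and $Y^+$ is an open collar extension. Take a volume form $\Omega=dz\wedge d\lambda$, with $\lambda$ a form on $Y^+$.

Two balls cover $Y\times0$, one containing its 0-handle and one containing its 1-handles. Choose $\chi_1,\chi_2$ supported in them, with sum one near $Y\times0$. Define divergence-free fields by $\iota_{X_j}\Omega=d(\chi_j\lambda)$. Their sum is $\partial_z$ near $Y\times0$. So $F=\exp(\tau X_1)\exp(\tau X_2)$ raises $z$ there by $\tau+O(\tau^2)$. For small $\tau>0$, the sets $F^j(Y\times0)$, $0\le j\le m$, are disjoint.

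After dilating $z$, the same holds for a connected open neighborhood $V$ of $\bar H$. Multiply $\Omega$ by a large constant and conjugate using (F1) in $V$, so that $\Omega=\mu$ near $\bar H$.

Let $Z$ be a compact subset of the product containing $\bar H$ and the two balls. If $\nu(M)>\Omega(Z)$, choose a volume form $\nu'$ equal to $\Omega$ near $Z$, with $\nu'-\nu$ compactly supported and of integral zero. By (F1) in the connected manifold $M\setminus\bar H$, we can carry $\nu'$ to $\nu$ while fixing $\bar H$. The corresponding conjugate of $F$ is as required. ∎

### 6.3. The upper bound

Apply Proposition 6.1 to $f$. Fix a ball $B\subset M_0\setminus D_*$ containing the $D_j$. Multiply $g$ by an element of $G(B,\mu)$ that undoes its permutation. Now $g$ is the identity near each $D_j$, and property (2) holds with $\kappa+1$ in place of $\kappa$.

Let $\Gamma$ be the fundamental group of the oriented frame bundle of $M$. It is a central extension of $\pi_1M$ by a group of order at most two, so the two groups have the same quasimorphisms. The tracks of the $D_j$ under $g$, based through $B$, give elements $\gamma_j\in\Gamma$. For $y\in\mathbb R^d$, put $|y|=\sum|y_j|$ and
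$$\sigma(y)=\sup_{\operatorname{def}\psi\le1}\Bigl|\sum_jy_j\psi(\gamma_j)\Bigr| .$$

For $\operatorname{def}\psi\le1$ we have
$$\Psi_{\nu^t}(g)=t\Psi_\mu(g)+\sum_jm_j\psi(\gamma_j),\qquad |\Psi_{\nu^t}(g)|\le s(f)+4(\kappa+1).$$
Letting $t\to0$ gives $\sigma(\mathbf m)\le s(f)+4(\kappa+1)$, where $\mathbf m=(m_j)$.

The seminorm $\sigma$ is finite exactly on the rational subspace
$$Z=\Bigl\{y:\sum_j y_j[\gamma_j]=0\text{ in }H_1(\Gamma;\mathbb R)\Bigr\}.$$
Since $|\mathbf m|\ge1/4$, the vector $\mathbf m$ lies in the open cone of $Z$ defined by $y_j>0$ and $\sigma(y)<(4\sigma(\mathbf m)+1)|y|$. Hence $\mathbf m=\sum_l\lambda_ly^l$ for finitely many integer vectors $y^l$ in this cone, with $\lambda_l>0$.

Put $p=\lceil4\sigma(\mathbf m)\rceil+2$ and $\omega_l=\prod_j\gamma_j^{y^l_j}$. A power of $\omega_l$ lies in $[\Gamma,\Gamma]$. Bavard duality [Bav] gives
$$\operatorname{scl}(\omega_l)=\tfrac12\sup_{\operatorname{def}\psi\le1}|\psi(\omega_l)|\le\tfrac12\bigl(\sigma(y^l)+|y^l|\bigr)<p\,|y^l| .$$
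So there is an even $N$ such that each $\omega_l^N$ is a product of $pq_l$ commutators, where $q_l=N|y^l|$.

Inside $D_j$, choose $Ny^l_j$ smaller marked discs of *type $l$* for each $l$, each of mass $\lambda_l/N$. Replace $m_jb_j$ in $\nu^t$ by the sum of their weighted forms. This does not change $\|g\|_{\nu^t}$, by (F1) inside $D_j$, where $g$ is the identity.

Let $\mathcal B\subset G(M_0\setminus D_*,\mu)$ be the group of maps permuting the small discs of each type. It preserves every $\nu^t$. Tracks define a homomorphism
$$\mathcal B\longrightarrow\prod_l\Gamma^{q_l}\rtimes\mathrm{Sym}(q_l).$$
By (F2) it is onto, and every element of $\prod_l\mathrm{Sym}(q_l)$ is the image of a ball element. The same is then true of all conjugates of such elements.

Order the small discs so that the $l$-th component $u_l\in\Gamma^{q_l}$ of the image of $g$ has ordered product $\omega_l^N$. Choose $c_l\in\Gamma^{q_l}$ with the same ordered product, and with each entry a product of $p$ commutators. The computation of (1), with $F$ a cyclic permutation, writes $u_l$ as a product of two conjugates of permutations and one conjugate of $c_l$.

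The element $c_l$ is a product of $2p$ commutators, each supported on one half of the coordinates. By (F5), each is a product of four conjugates of the permutation exchanging the two halves. Doing this for all $l$ at once gives
$$g=wr,$$
where $w$ is a product of $8p+2$ ball elements of $\mathcal B$, and $r$ has trivial image.

Let $D'$ be the union of $D_*$ and the small discs. By (F3), $r\in G(M_0\setminus D',\mu)$. Its flux is zero, because $g,w\in G'(M_0,\mu)$ and removing discs does not change $H_1$.

The form $t^{-1}\nu^t$ equals $\mu$ on $M_0\setminus D'$, and its volume on $M_0$ tends to infinity as $t\to0$. The map $r$ does not depend on $t$. So Proposition 6.2 applies in $M_0$ for small $t$, and
$$\|f\|_\mu\le(\kappa+1)+(8p+2)+3(\kappa+29).$$
Since $p\le4s(f)+16(\kappa+1)+3$, Theorem C follows. ∎

## 7. Proof of Corollary D

Normalize the volume to one, and write $G'=G'(M,\mu)$.

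(1) If every $\psi$ is a homomorphism, then every $\Psi_\mu$ vanishes on products of isotopies supported in balls. So $s=0$ on $G'$, and $\|\cdot\|_\mu\le C_n$. Now apply Theorem A and Lemma 5.6.

(2) A homomorphism $\psi$ gives zero on $G'$, while an essential $\psi$ gives a nonzero quasimorphism on $G'$ [Po; BK, §4]. It remains to prove surjectivity.

Let $\phi$ be a quasimorphism on $G'$. By Theorem A it vanishes on volume-preserving ball elements, so $|\phi(f)|\le\operatorname{def}(\phi)\|f\|_\mu$. Theorem C and homogeneity give $|\phi|\le c\,s$, where $c=C_n\operatorname{def}\phi$. Apply this to $\prod_if_i^{ja_i}$, divide by $j$, and let $j\to\infty$. We obtain
$$\Bigl|\sum_ia_i\phi(f_i)\Bigr|\le\sup_{\operatorname{def}\psi\le c}\Bigl|\sum_ia_i\Psi_\mu(f_i)\Bigr| \tag{7}$$
for all $f_i\in G'$ and all integers $a_i$, and hence for all real $a_i$.

The set $X=\{\Psi_\mu|_{G'}:\operatorname{def}\psi\le c\}\subset\mathbb R^{G'}$ is convex and symmetric. It is also compact. Indeed, after subtracting a homomorphism, we may assume that $\psi$ vanishes on fixed elements representing a basis of $H_1(M;\mathbb R)$. Such $\psi$ of defect at most $c$ form a pointwise compact set. On this set $\Psi_\mu(f)$ is continuous, since it is within $c/j$ of $\frac1j\int\psi([f^j]_x)\mu$, a finite linear combination of values of $\psi$.

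By (7) and the Hahn–Banach theorem, $\phi\in X$. ∎
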